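\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\M}[1]{\overline{M}_{0,#1}}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
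\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Psef}{\overline{\Eff}}
\newcommand{\cMov}{\overline{\Mov}}

\title{The cone conjecture for $\overline{M}_{0,7}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kawamata--Morrison--Totaro cone conjecture for $\M{7}$, and show that its effective cone has only finitely many extremal rays up to pseudo-automorphisms. We also show that all line bundles on $\M{n}$ have finitely generated section rings if and only if $n \leq 7$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $(X,\Delta)$ be a Calabi--Yau pair, i.e., a complex projective klt pair with $K_X+\Delta \sim_\Q 0$. The birational self-maps of $X$ that are isomorphisms in codimension one and preserve $\Delta$ form a group $\PsAut(X,\Delta)$. If $X$ is $\Q$-factorial, this group acts on the effective cone $\Eff(X)$ and on
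$$
\Mov^e(X) := \cMov(X) \cap \Eff(X).
$$
These cones often have infinitely many extremal rays. The conjecture of Morrison and Kawamata, in the form given by Totaro \cite{Tot10}, says that the group accounts for this:

\begin{conjecture} \label{conj-cone}
Let $(X,\Delta)$ be a $\Q$-factorial Calabi--Yau pair. Then the action of $\PsAut(X,\Delta)$ on $\Mov^e(X)$ has a rational polyhedral fundamental domain.
\end{conjecture}

Let $\M{n}$ be the moduli space of stable $n$-pointed rational curves, and let $B_2$ be the sum of the boundary divisors along which exactly two marked points collide. Then $(\M{7}, \frac13 B_2)$ is a Calabi--Yau pair, and we settle the conjecture in this case.

\begin{theorem} \label{thm-cone}
Conjecture \ref{conj-cone} holds for $(\M{7}, \frac13 B_2)$. Moreover, up to pseudo-automorphisms, the cone $\Eff(\M{7})$ has finitely many extremal rays and the Cox ring of $\M{7}$ has finitely many generators.
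\end{theorem}

The interest in this example goes back to Hu and Keel, who asked whether $\M{n}$ is a Mori dream space \cite[Question 3.2]{HK00}. This is true for $n \leq 6$, where the effective cone and the Cox ring are known \cite{HT02, Cas09}. It is false for $n \geq 10$ by \cite{CT15, GK16, HKL18}, see also \cite{CLTU23}, and for $n \geq 8$ by \cite{Mul25}. On $\M{7}$, Dutour Sikiri\'c and Jovinelly found more than $100\,000$ extremal divisors \cite{DJ22}. Very recently Braun showed that there are infinitely many, by proving that a triple cover of $\M{7}$ is birational to the Hilbert square of a K3 surface \cite{Bra26}. Thus $\M{7}$ is not a Mori dream space. Theorem \ref{thm-cone} provides the missing upper bound: the question of Hu and Keel has a positive answer for $n=7$ once the symmetries are taken into account.

Even if the Cox ring is not finitely generated, one may hope to carry out Mori's program for one divisor at a time. For the symmetric divisors on $\M{7}$ this was done by Moon \cite{Moo17}, while the constructions of \cite{CT15, GK16, HKL18} show that it can fail for $n \geq 10$. Our second result determines the exact range.

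\begin{theorem} \label{thm-fg} \
\begin{enumerate}[a)]
\item Every line bundle on $\M{n}$ with $n \leq 7$ has a finitely generated section ring. It has an effective multiple if it is pseudoeffective, and it is semiample if it is nef.
\item For every $n \geq 8$ there is a big line bundle on $\M{n}$ whose section ring is not finitely generated.
\end{enumerate}
\end{theorem}

\subsection{A general strategy}
It is convenient to treat cones and rings at the same time. Let $X$ be a normal $\Q$-factorial projective variety with $H^1(X,\sO_X)=0$. For Weil divisors $D_1, \ldots, D_r$ we set
$$
R(X; D_1, \ldots, D_r) := \bigoplus_{m \in \N^r} H^0\Big(X, \sum_j m_j D_j\Big).
$$

\begin{definition} \label{def-dream}
A cone $\Pi \subset \Eff(X)$ is a Mori dream cone if it is generated by the classes of divisors $D_1, \ldots, D_r$ such that $R(X; D_1, \ldots, D_r)$ is finitely generated.

Let $\Gamma$ be a group acting on $X$ by pseudo-automorphisms. We say that $X$ is a Mori dream space up to $\Gamma$ if there are finitely many Mori dream cones whose $\Gamma$-translates contain all the rational big classes.
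\end{definition}

This property formally implies the cone conjecture, see Proposition \ref{prop-formal}; related formalisms can be found in \cite{GLSW24, OYZ26}. For a hyperk\"ahler manifold of K3$^{[n]}$-type it follows from the work of Markman and others. Braun's triple cover therefore gives us control over a birational model $Z$ of $\M{7}$. However, $Z$ has Picard number $21$ and $\M{7}$ has Picard number $42$, and the lattice theory does not see the multiplicities of a divisor along the $21$ missing divisors. These are handled by the following statement, which holds in every dimension.

\begin{theorem} \label{thm-lift}
Let $(Z,\Delta_Z)$ be a $\Q$-factorial Calabi--Yau pair with $H^1(Z,\sO_Z)=0$. Let $f: X \dashrightarrow Z$ be a birational contraction from a normal $\Q$-factorial projective variety. Assume that every $f$-exceptional divisor has log discrepancy less than one with respect to $(Z,\Delta_Z)$.
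\begin{enumerate}[a)]
\item If $\Pi$ is a Mori dream cone on $Z$ containing a big class, then
$$
\{ D \in \Eff(X) \ | \ f_* D \in \Pi \}
$$
is a Mori dream cone on $X$.
\item Let $\Gamma$ act on $X$ and $Z$ by pseudo-automorphisms such that $f$ is equivariant. If $Z$ is a Mori dream space up to $\Gamma$, then so is $X$.
\end{enumerate}
\end{theorem}

The idea of lifting the cone conjecture along the contraction of boundary components is due to Xu \cite{Xu24}, who used an anticanonical MMP to treat pairs with $\dim X \leq 4$ and $\kappa(X,-K_X) \geq \dim X-2$. In our case $\kappa(X,-K_X)=0$. The point of Theorem \ref{thm-lift} is that it lifts finite generation itself, so no form of the abundance conjecture is needed. For its proof we pass to a multi-cone over a model of $Z$ and apply Birkar's special log canonical MMP \cite{Bir12}, in the spirit of Moraga's extraction of non-canonical places \cite{Mor20}. Combined with a theorem of Gachet \cite{Gac25}, it also yields

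\begin{corollary} \label{cor-quotient}
Let $Y$ be a projective hyperk\"ahler manifold of K3$^{[n]}$-type, and let $(Z,\Delta_Z)$ be its quotient by a finite group of automorphisms. Let $(X,\Delta) \to (Z,\Delta_Z)$ be a crepant birational morphism from a $\Q$-factorial Calabi--Yau pair such that all the exceptional divisors are components of $\Delta$. Then Conjecture \ref{conj-cone} holds for $(X,\Delta)$.
\end{corollary}

For the second half of Theorem \ref{thm-fg} we show that the pseudoeffective cone of $\M{7}$ has an irrational facet, defined over $\Q(\sqrt{21})$. We then apply Cutkosky's construction \cite{Cut86} to a ruled model of the universal curve.

\subsection{Future directions}
Our proof does not produce a list of the orbits in Theorem \ref{thm-cone}, nor a bound for their number.

\begin{problem}
Is every extremal divisor on $\M{7}$ the image of one of the divisors listed in \cite{DJ22} under a pseudo-automorphism?
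\end{problem}

The Torelli theorem and the MMP confine us to characteristic zero. The effective cone of $\M{7}$ is known to be larger in characteristic two \cite{DJ22}, so the following question does not reduce to our result.

\begin{problem}
Does Theorem \ref{thm-cone} hold in positive characteristic?
\end{problem}

\section{Notation and first results}

All varieties are defined over $\C$, and our reference for singularities of pairs is \cite{KM98}. We denote by $a(E)$ the log discrepancy of a divisor $E$ over a pair $(X,\Delta)$. Thus a prime divisor on $X$ with coefficient $d$ in $\Delta$ has $a(E)=1-d$. A birational contraction is a birational map whose inverse contracts no divisor. Fundamental domains are always taken for the image of the group in $\mathrm{GL}(N^1(X))$, where $N^1(X)$ is the real N\'eron--Severi space.

In this section $X$ is a normal $\Q$-factorial projective variety with $H^1(X,\sO_X)=0$, so numerical and $\Q$-linear equivalence coincide. We recall two standard facts about the rings $R(X;D_1,\ldots,D_r)$.

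\begin{enumerate}[(R1)]
\item Finite generation depends only on the cone in $N^1(X)$ generated by the $D_j$. It passes to rational polyhedral subcones. It holds for a rational polyhedral cone that is a finite union of rational polyhedral cones for which it holds. If it holds, the intersection of the cone with $\Eff(X)$ is rational polyhedral, hence a Mori dream cone. See \cite[Sect.1.1.2]{ADHL15}.

\item A Mori dream cone is a finite union of \emph{chambers} of the same dimension \cite[Prop.4.7]{ELMNP06}. By a chamber we mean a cone generated by Cartier divisors $D_1,\ldots,D_r$ with the following property. There are a resolution $\mu: \tilde X \to X$ and decompositions $\mu^*D_j=M_j+F_j$, with $M_j$ basepoint free and $F_j$ effective, such that
\begin{equation} \label{eq-chamber}
\Big|\mu^* \sum m_j D_j\Big| = \Big|\sum m_j M_j\Big| + \sum m_j F_j \qquad \text{for all } m \in \N^r.
\end{equation}
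\end{enumerate}

For a prime divisor $P$ over $X$ and an effective $\Q$-divisor $D$, let $o_P(D)$ be the asymptotic order of vanishing of the linear systems $|mD|$ along $P$. This is a non-negative convex function of $D$. By \eqref{eq-chamber} it is linear on every chamber, so it extends to a continuous function on every Mori dream cone.

We will also use the following results of Looijenga and Birkar.

\begin{theorem}[{\cite[Thm.3.8, Prop.4.1, Appl.4.14]{Loo14}}] \label{thm-loo}
Let $C$ be an open convex cone in a finite-dimensional real vector space $V$, such that $\overline C$ contains no line. Let $\Gamma \subset \mathrm{GL}(V)$ preserve $C$ and a lattice, and let $C^+$ be the convex hull of the rational points of $\overline C$.
\begin{enumerate}[a)]
\item For rational polyhedral cones $\Pi, \Pi' \subset C^+$, the set $\{\gamma \Pi \cap \Pi' \ | \ \gamma \in \Gamma\}$ is finite.
\item If $\Gamma \cdot \Pi \supset C$ for a rational polyhedral cone $\Pi \subset C^+$, then $\Gamma \cdot \Pi=C^+$, and $\Gamma$ has a rational polyhedral fundamental domain in $C^+$.
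\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Thm.1.1]{Bir12}}] \label{thm-birkar}
Let $W \to U$ be a surjective projective morphism of normal quasi-projective varieties. Let $A$ and $B$ be effective $\Q$-divisors on $W$ such that $A$ is $\Q$-Cartier, the pair $(W,B+A)$ is log canonical, and $K_W+B+A \sim_\Q 0$. Then $(W,B)$ has a Mori fibre space or a good log minimal model over $U$.
\end{theorem}

In both cases the relative log canonical algebra of $(W,B)$ is finitely generated over $\sO_U$. This is all that we need.

\begin{proposition} \label{prop-formal}
Assume that $X$ is a Mori dream space up to $\Gamma$.
\begin{enumerate}[a)]
\item Every rational polyhedral cone in $\Psef(X)$ is a Mori dream cone. In particular it is contained in $\Eff(X)$.
\item There is a Mori dream cone $\Pi$ containing an ample class such that $\Gamma \cdot \Pi = \Eff(X)$.
\item The group $\Gamma$ has rational polyhedral fundamental domains in $\Eff(X)$ and in $\Mov^e(X)$.
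\item Every nef $\Q$-divisor on $X$ is semiample.
\item Up to isomorphism there are only finitely many varieties $\Proj R(X;D)$ with $D$ effective.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi_1, \ldots, \Pi_k$ be the cones of Definition \ref{def-dream}, and let $H$ be an ample divisor.

a) Let $\Pi' \subset \Psef(X)$ be rational polyhedral. By (R1) we may enlarge $\Pi'$ and assume that $H \in \Pi'$. The rational big classes are then dense in $\Pi'$. By Theorem \ref{thm-loo}, applied to the big cone, there are only finitely many cones $\gamma \Pi_i \cap \Pi'$. They are closed and contain a dense subset of $\Pi'$, so they cover $\Pi'$. Each of them is a Mori dream cone, and we conclude by (R1).

b) Let $\Pi$ be generated by $H$ and the $\Pi_i$. It is a Mori dream cone by a). Every effective class lies in some rational polyhedral cone $\Pi' \subset \Eff(X)$, and we have just seen that $\Pi' \subset \Gamma \cdot \Pi$.

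c) For $\Eff(X)$ this follows from b) and Theorem \ref{thm-loo}. For the movable cone, set
$$
\Pi_0 := \{ D \in \Pi \ | \ o_P(D)=0 \text{ for all prime divisors } P \subset X \}.
$$
This is a convex cone and a union of faces of finitely many chambers, so it is rational polyhedral. By \eqref{eq-chamber} it is contained in $\cMov(X)$. Conversely let $D \in \Pi \cap \cMov(X)$. For $\varepsilon>0$ the class $D+\varepsilon H$ lies in $\Pi$ and in the interior of the movable cone. Hence all the $o_P$ vanish at the nearby rational points of $\Pi$, and by continuity $D \in \Pi_0$. Thus $\Mov^e(X)=\Gamma \cdot \Pi_0$, and we apply Theorem \ref{thm-loo} to the interior of the movable cone.

d) Let $D$ be a nef $\Q$-divisor. By a), the cone generated by $D$ and $H$ is a Mori dream cone. For every prime divisor $P$ over $X$ we have $o_P(D+\varepsilon H)=0$, hence $o_P(D)=0$. By \eqref{eq-chamber} a multiple of $D$ is basepoint free.

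e) By b) we may assume that $D = \sum m_jD_j$ lies in one of finitely many chambers. By \eqref{eq-chamber}, the variety $\Proj R(X;D)$ is obtained from $\tilde X$ by contracting the curves on which $\sum m_jM_j$ has degree zero. So it depends only on the set of indices $j$ with $m_j>0$.
\end{proof}

We come to the lifting theorem.

\begin{proof}[Proof of Theorem \ref{thm-lift}]
Statement b) follows from a) and Proposition \ref{prop-formal},b), since $f_*$ is equivariant and maps $\Eff(X)$ to $\Eff(Z)$. Let us prove a).

{\em Step 1. Reduction to one divisor and one chamber.}
By \cite[Cor.1.4.3]{BCHM10}, an exceptional divisor of log discrepancy less than one over a klt pair is the unique exceptional divisor of a projective birational morphism from a $\Q$-factorial variety. Extracting the $f$-exceptional divisors one after the other, we obtain a sequence of crepant morphisms of $\Q$-factorial Calabi--Yau pairs
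$$
X_k \to \ldots \to X_1 \to Z.
$$
The variety $X_k$ is isomorphic to $X$ in codimension one. By induction we may therefore assume that $f$ is a morphism with a single exceptional divisor $E$.

By (R1) it suffices to show that the ring attached to the cone $(f_*)^{-1}(\Pi)$ is finitely generated. The relative interior of $\Pi$ consists of big classes. By (R1) and (R2) we may thus assume that $\Pi$ is a chamber, with generators $D_1,\ldots,D_r$ such that $D:=\sum D_j$ is big. Choose $\mu: \tilde Z \to Z$ and $\mu^*D_j=M_j+F_j$ as in (R2), such that $E$ is a divisor on $\tilde Z$. Set
$$
D_j' := f^*D_j - \ord_E(F_j) E.
$$
By \eqref{eq-chamber} we have, for all $m \in \N^r$ and $k \in \Z$,
\begin{equation} \label{eq-sections}
H^0\Big(X, \sum m_jD_j' - kE\Big) = \Big\{ s \in H^0\Big(\tilde Z, \sum m_jM_j\Big) \ \Big| \ \ord_E(s) \geq k \Big\}.
\end{equation}
The cone $(f_*)^{-1}(\Pi)$ is the union of the cone generated by $D_1',\ldots,D_r', E$ and the cone generated by $D_1',\ldots,D_r', -E$. The condition in \eqref{eq-sections} is empty for $k \leq 0$, so the ring of the first cone is a polynomial ring over the finitely generated ring
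$$
R:=R(Z;D_1,\ldots,D_r).
$$
It remains to treat $R':=R(X;D_1',\ldots,D_r',-E)$.

{\em Step 2. A better model.}
The divisor $\sum M_j$ is big and basepoint free, so it defines a birational morphism
$$
\tilde Z \to Z' := \Proj R(Z;D)
$$
onto a normal variety. Every $M_j$ has degree zero on the contracted curves, so the morphism given by $|M_j|$ factors through $Z'$. Hence $M_j$ is the pull-back of a basepoint free Cartier divisor on $Z'$.

The map $Z \dashrightarrow Z'$ is a birational contraction \cite[Lemma 1.6]{HK00}. Let $\Delta_{Z'}$ be the push-forward of $\Delta_Z$. A pluricanonical form trivialising a multiple of $K_Z+\Delta_Z$ also trivialises that multiple of $K_{Z'}+\Delta_{Z'}$. Thus $(Z',\Delta_{Z'})$ is a Calabi--Yau pair with the same log discrepancies as $(Z,\Delta_Z)$, and $E$ is exceptional over $Z'$. Using \cite[Cor.1.4.3]{BCHM10} again, we extract $E$ by a crepant morphism
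$$
(X',\Delta') \to (Z',\Delta_{Z'})
$$
with $X'$ being $\Q$-factorial. The coefficient of $E$ in $\Delta'$ is $\varepsilon:=1-a(E)$, which is positive by assumption. Let $L_j$ be the basepoint free divisor on $X'$ corresponding to $M_j$. By \eqref{eq-sections},
$$
R \simeq R(X';L_1,\ldots,L_r), \qquad R' \simeq R(X';L_1,\ldots,L_r,-E).
$$

{\em Step 3. The multi-cone.}
Let $p: W \to X'$ be the total space of $\bigoplus_j \sO_{X'}(-L_j)$, that is,
$$
W=\Spec_{X'} \bigoplus_{m \in \N^r} \sO_{X'}\Big(\sum m_jL_j\Big).
$$
Then $H^0(W,\sO_W)=R$ and
\begin{equation} \label{eq-Rprime}
R' = \bigoplus_{k \in \N} H^0(W,-k\,p^*E).
\end{equation}
Since the $L_j$ are basepoint free, $W$ is a closed subvariety of some $X' \times \C^N$. The Stein factorisation of the second projection shows that $W \to U:=\Spec R$ is projective and surjective.

Let $H_1,\ldots,H_r \subset W$ be the coordinate hyperplane subbundles. We have $K_W+\sum H_j \sim p^*K_{X'}$, hence
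$$
K_W + p^*\Delta' + \sum H_j \sim_\Q 0.
$$
The pair $(W,p^*\Delta'+\sum H_j)$ is locally the product of $(X',\Delta')$ with $\C^r$ and its coordinate hyperplanes, so it is log canonical. Set
$$
A:=\varepsilon\, p^*E, \qquad B:=p^*\Delta'+\sum H_j - A.
$$
These divisors are effective, and $K_W+B \sim_\Q -\varepsilon\, p^*E$. By Theorem \ref{thm-birkar}, a Veronese subring of \eqref{eq-Rprime} is a finitely generated $R$-algebra. By (R1), the ring $R'$ is finitely generated.
\end{proof}

Finally we recall what is known about a projective hyperk\"ahler manifold $Y$ of K3$^{[n]}$-type. Let $q$ be the Beauville--Bogomolov form, which has signature $(1,\rho(Y)-1)$ on $N^1(Y)$. Birational maps between hyperk\"ahler manifolds are isomorphisms in codimension one and preserve $q$.

\begin{enumerate}[(H1)]
\item We have $q(E,E') \geq 0$ for distinct prime divisors, and $q(P,E) \geq 0$ for $P \in \cMov(Y)$. A big $\Q$-divisor $D$ has a decomposition $D=P+N$ into $\Q$-divisors, where $N \geq 0$ is its asymptotic fixed part, $P \in \cMov(Y)$, $q(P)>0$ and $q(P,N)=0$ \cite[Sect.4]{Bou04}.

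\item There is a rational polyhedral cone $\Sigma \subset \cMov(Y)$ whose translates under $\Bir(Y)$ contain all the rational points of $\cMov(Y)$ \cite[Thm.6.25]{Mar11}.

\item The cone $\Sigma$ is a finite union of rational polyhedral cones, each of which is contained in the nef cone of a hyperk\"ahler birational model of $Y$. Indeed the walls between these nef cones are orthogonal to integral classes of bounded square, and only finitely many such walls meet the interior of $\Sigma$ \cite{MY15}.

\item A nef line bundle on a projective manifold of K3$^{[n]}$-type is semiample. For $q>0$ this is the basepoint free theorem; for $q=0$ see \cite{BM14, Mar14} and \cite[Cor.1.1]{Mat17}.
\end{enumerate}

\begin{lemma} \label{lemma-HK}
The manifold $Y$ is a Mori dream space up to $\Bir(Y)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a face of one of the cones in (H3), and assume that $\sigma$ contains a class with $q>0$. Let $I(\sigma)$ be the set of prime divisors orthogonal to $\sigma$. These lie in a negative definite subspace and in an open half-space, and their mutual products are non-negative. So they are linearly independent, and $I(\sigma)$ is finite. Let $\Pi_\sigma$ be the cone generated by $\sigma$ and $I(\sigma)$.

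By (H4) the cone $\sigma$ is generated by divisors that are semiample on one birational model, so it is a Mori dream cone \cite[Lemma 2.8]{HK00}. Let $P \in \sigma$ be a divisor, and let $N \neq 0$ be an effective divisor supported on $I(\sigma)$. Since $q(P+N,N)=q(N)<0$, some component $E$ of $N$ satisfies $q(P+N,E)<0$. By (H1) it is a fixed component of $|P+N|$. By induction on $N$ we get $H^0(Y,P+N)=H^0(Y,P)$. Hence the ring of $\Pi_\sigma$ is a polynomial ring over the ring of $\sigma$, and $\Pi_\sigma$ is a Mori dream cone.

Now let $D=P+N$ be a big $\Q$-divisor. By (H2) we may assume that $P$ lies in the relative interior of some $\sigma$ as above. If $E$ is a component of $N$, the linear form $q(E,\cdot)$ is non-negative on $\sigma$ and vanishes at $P$. So $E \in I(\sigma)$, and $D \in \Pi_\sigma$.
\end{proof}

\section{The moduli space of seven-pointed rational curves} \label{section-M07}

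Throughout this section we set
$$
X:=\M{7}, \qquad \Delta:=\tfrac13 B_2.
$$
The fourfold $X$ is smooth and rational, with $\rho(X)=42$. Its boundary is a simple normal crossings divisor whose components $D_I$ are indexed by the subsets $I \subset \{1,\ldots,7\}$ with two or three elements. The divisor $B_2=\sum_{|I|=2}D_I$ has $21$ components.

Our main results will be deduced from

\begin{theorem} \label{thm-details} \
\begin{enumerate}[a)]
\item The variety $X$ is a Mori dream space up to $\PsAut(X,\Delta)$.
\item The cone $\Psef(X)$ has a face of codimension one that is not contained in a rational hyperplane.
\end{enumerate}
\end{theorem}

\subsection{Geometry of a K3 surface}
Set $h(x):=x(x-1)$. The equation
$$
w^3=h(x)h(y)
$$
defines a cyclic triple cover of $\PP^1 \times \PP^1$, branched along the six lines $x \in \{0,1,\infty\}$ and $y \in \{0,1,\infty\}$. This cover has nine singular points of type $A_2$. Its minimal resolution $S$ is a K3 surface with holomorphic two-form
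$$
\omega_S = \frac{dx \wedge dy}{w^2}.
$$
It is one of the two surfaces studied by Vinberg \cite{Vin83}. We denote by $\tau$ a generator of the covering group.

Let $C_i$ and $C_j'$, for $i,j \in \Z/3\Z$, be the $(-2)$-curves over the lines $x=\mathrm{const}$ and $y=\mathrm{const}$ of the branch locus. Over the intersection of two such lines there are two exceptional curves $E_{ij}$ and $E_{ij}'$, labelled so that
$$
C_i,\ E_{ij},\ E_{ij}',\ C_j'
$$
is a chain. Let $F$ and $F'$ be the fibre classes of $x$ and $y$. They are orthogonal to the exceptional curves, and
$$
F^2=F'^2=F \cdot C_i=F' \cdot C_j'=0, \qquad F \cdot C_j'=F' \cdot C_i=1, \qquad F \cdot F'=3.
$$
The $18$ exceptional curves, $F$ and $F'$ are linearly independent and $\tau$-invariant. Therefore
\begin{equation} \label{eq-rho}
\rho(S)=20, \quad \text{and } \tau \text{ acts trivially on } N^1(S).
\end{equation}

For $i \in \Z/3\Z$ consider the chain
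\begin{equation} \label{eq-chains}
E_{i,i+1},\ C_i,\ E_{ii},\ E_{ii}',\ C_i',\ E_{i+1,i}'.
\end{equation}
These are three disjoint configurations of type $A_6$. Let $V \subset N^1(S)$ be their orthogonal complement. It is a rational plane of signature $(1,1)$.

\begin{lemma} \label{lemma-irrational}
The plane $V$ contains a nef class $e$ with $e^2=0$ that is not proportional to a rational class.
\end{lemma}

\begin{proof}
Denote by $D \mapsto \bar D$ the orthogonal projection onto $V$. The inverse of the Cartan matrix of $A_6$ has entries $k(7-l)/7$ for $k \leq l$. In each chain \eqref{eq-chains}, the class $F'$ meets only the second curve and $F$ meets only the fifth. Hence
$$
\bar F^2=\bar F'^2=3 \cdot \frac{10}{7}, \qquad \bar F \cdot \bar F' = 3+3 \cdot \frac47.
$$
The classes $\frac13(\bar F+\bar F')$ and $7(\bar F-\bar F')$ are thus orthogonal, with squares $2$ and $-42$. In this rational basis the intersection form on $V$ is
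$$
2(s^2-21t^2).
$$
In particular its isotropic lines are irrational. Let $e \in V$ be a non-zero isotropic class in the closure of the positive cone. We have to show that $e \cdot C \geq 0$ for every irreducible curve $C$ that does not belong to the chains \eqref{eq-chains}.

The difference $\bar C - C$ is an effective combination of the curves \eqref{eq-chains}. So if $\bar C^2 \geq 0$, then $\bar C$ lies in the closure of the positive cone, and $e \cdot C=e \cdot \bar C \geq 0$.

Suppose now that $\bar C^2<0$. We have $\bar C^2=C^2+d$, where $d \geq 0$ is the square of a vector in the lattice $(A_6^*)^{\oplus 3}$. Thus $C^2=-2$ and $d<2$. The non-zero vectors of $A_6^*$ with square less than two have square $\frac67$, $\frac{10}{7}$ or $\frac{12}{7}$. It follows that
$$
\bar C^2 \in \Big\{ -2, -\frac87, -\frac47, -\frac27 \Big\}.
$$
Consequently one of the equations
$$
s^2-21t^2=-u^2, \qquad s^2-21t^2=-7u^2, \qquad s^2-21t^2=-14u^2
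$$
has a solution in coprime integers with $u \neq 0$. In the first two cases $s^2+u^2 \equiv 0 \bmod 3$, so $3$ divides $s$ and $u$, and then also $t$. In the last case the right-hand side has odd $2$-adic valuation, whereas the left-hand side has even valuation because $21 \equiv 5 \bmod 8$. Each case gives a contradiction.
\end{proof}

\subsection{Geometry of $X$ and construction of a contraction}
We set
$$
Y:=S^{[2]}, \qquad Z:=Y/\langle \tau \rangle.
$$
A subscheme of length two that is fixed by $\tau$ is supported on the fixed locus in $S$. So the fixed locus in $Y$ has dimension at most two, and $Y \to Z$ is \'etale in codimension one. Hence $(Z,0)$ is a $\Q$-factorial Calabi--Yau pair with $H^1(Z,\sO_Z)=0$. In the coordinates of $S \times S$, the divisor $3K_Z$ is trivialised by
\begin{equation} \label{eq-OmegaZ}
\Omega_Z = \frac{(dx_1 \wedge dy_1 \wedge dx_2 \wedge dy_2)^{\otimes 3}}{\big(h(x_1)h(y_1)h(x_2)h(y_2)\big)^2}.
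\end{equation}
Let $2\delta$ be the class of the exceptional divisor of the Hilbert--Chow morphism. By \eqref{eq-rho}, pull-back gives an identification
\begin{equation} \label{eq-N1}
N^1(Z)=N^1(Y)=N^1(S) \oplus \R\delta,
\end{equation}
which preserves effective classes and big classes. In particular $\rho(Z)=21$.

There is a corresponding form on $X$. The Lie algebra $\mathfrak{sl}_2$ acts on $(\PP^1)^7$ through the vector fields $\xi_k=\sum_i z_i^{k+1}\partial_{z_i}$, for $k=-1,0,1$. Let $\nu$ be the contraction of $dz_1 \wedge \ldots \wedge dz_7$ with $\xi_{-1} \wedge \xi_0 \wedge \xi_1$, and set
$$
\Omega_X := \frac{\nu^{\otimes 3}}{\prod_{i<j}(z_i-z_j)}.
$$
An element of $\mathrm{SL}_2$ with second row $(c,d)$ multiplies both the numerator and the denominator by $\prod_i (cz_i+d)^{-6}$. So $\Omega_X$ is a nowhere vanishing tricanonical form on $M_{0,7}$. When $k$ points collide at a rate $s \to 0$, the form $\nu$ behaves like $s^{k-2}ds$ and the denominator like $s^{k(k-1)/2}$. The order of $\Omega_X$ along $D_I$ is therefore $-1$ if $|I|=2$ and $0$ if $|I|=3$, that is,
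\begin{equation} \label{eq-divOmega}
\operatorname{div}(\Omega_X)=-B_2.
\end{equation}
Thus $(X,\Delta)$ is a Calabi--Yau pair.

The relation between $X$ and $Y$ was discovered by Braun \cite{Bra26}, who obtains it through a variety of lines. We need to keep track of the forms $\Omega_X$ and $\Omega_Z$, so we give a direct proof.

\begin{proposition} \label{prop-birational}
There is a birational map $f: X \dashrightarrow Z$ such that $f^*\Omega_Z$ is a constant multiple of $\Omega_X$.
\end{proposition}

\begin{proof}
Consider the tori
$$
\hat T := \{(a,b) \in (\C^*)^3 \times (\C^*)^3 \ | \ a_1a_2a_3=b_1b_2b_3\}, \qquad T:=\hat T/\C^*.
$$
Let $\iota$ be the inversion of $T$, and let $\omega_T$ be an invariant volume form. Write $p:=a_1a_2a_3$ and $v(a):=\prod_{i<j}(a_i-a_j)$. We will show that $Z$ and $X$ are both birational to $T/\langle \iota \rangle$, and that both forms pull back to a constant multiple of
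$$
\Omega_T := \frac{p^2}{v(a)v(b)} \, \omega_T^{\otimes 3}.
$$

{\em Step 1. The variety $Z$.}
The function field of the quotient of $S \times S$ by the diagonal action of $\tau$ is generated by $x_1,y_1,x_2,y_2$ and $u=w_1/w_2$. Set
$$
a=\Big(\frac{x_1}{x_2}, \frac{x_1-1}{x_2-1}, 1\Big), \qquad b=u \cdot \Big(\frac{y_2}{y_1}, \frac{y_2-1}{y_1-1}, 1\Big).
$$
Then $a_1a_2a_3=b_1b_2b_3=h(x_1)/h(x_2)$. We recover $u$ as $b_3/a_3$, and we recover the $x_i$ and $y_i$ by solving linear equations. So this defines a birational map to $T$. Exchanging the two factors of $S \times S$ corresponds to $\iota$. Hence $Z$ is birational to $T/\langle \iota \rangle$.

We have
$$
\frac{da_1}{a_1} \wedge \frac{da_2}{a_2} = \frac{x_2-x_1}{h(x_1)h(x_2)} \, dx_1 \wedge dx_2, \qquad \frac{a_1a_2a_3}{v(a)} = \pm \frac{h(x_1)h(x_2)}{(x_1-x_2)^3},
$$
and the same formulas hold for $b/b_3$ and $(y_2,y_1)$. Since $\omega_T$ is a constant multiple of the wedge product of the logarithmic differentials of $a_1/a_3$, $a_2/a_3$, $b_1/b_3$ and $b_2/b_3$, the form $\Omega_T$ is a constant multiple of \eqref{eq-OmegaZ}.

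{\em Step 2. The variety $X$.}
Set $\alpha(t):=\prod_i(t-a_i)$ and $\beta(t):=\prod_j(t-b_j)$. At a general point of $\hat T$ we can write
\begin{equation} \label{eq-kappa}
\alpha(t)-\beta(t)=\kappa\, t\,(t-c), \qquad \kappa=\sum b_j-\sum a_i.
\end{equation}
Thus $\{0,\infty,c\}$ is a fibre of $\alpha/\beta: \PP^1 \to \PP^1$. We define
$$
T \dashrightarrow M_{0,7}, \qquad (a,b) \mapsto (a_1,a_2,a_3,b_1,b_2,b_3,c).
$$
Given seven general points $z_1, \ldots, z_7 \in \PP^1$, let $\varphi$ be a rational function with divisor $z_1+z_2+z_3-z_4-z_5-z_6$. A preimage in $T$ amounts to a coordinate on $\PP^1$, up to scaling, in which the fibre of $\varphi$ through $z_7$ is $\{0,\infty,z_7\}$. There are exactly two such coordinates, and they are inverse to each other. Hence $X$ is birational to $T/\langle \iota \rangle$.

{\em Step 3. The form $\Omega_X$.}
We use $(a,b,c)$ as coordinates on $\C^7$. Near a general point, the image of $\hat T$ in $\C^7$ is defined by the vanishing of
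$$
g_1:=\log \frac{\alpha(0)}{\beta(0)}, \qquad g_2:=\log \frac{\alpha(c)}{\beta(c)}.
$$
Both functions are annihilated by $\xi_0$, and $g_1$ does not depend on $c$. Using \eqref{eq-kappa} we find, along $\hat T$,
$$
\xi_{-1}g_1=\sum \frac1{a_i}-\sum \frac1{b_j}=-\frac{\kappa c}{p}, \qquad \xi_{-1}g_2=0, \qquad \xi_1g_2=-\kappa, \qquad \frac{\partial g_2}{\partial c}=\frac{\kappa c}{\beta(c)}.
$$
Let $\eta$ be the wedge product of the logarithmic differentials of $a_1,a_2,a_3,b_1,b_2$. At the points of $\hat T$ we have
$$
dz_1 \wedge \ldots \wedge dz_7 = \pm \frac{p^2\beta(c)}{\kappa c} \, dg_1 \wedge dg_2 \wedge \eta.
$$
We normalise $\omega_T$ so that its pull-back to $\hat T$ is the contraction of $\eta$ with $\xi_0$. Since $dg_1$ and $dg_2$ restrict to zero on $\hat T$, we obtain
$$
\nu|_{\hat T} = \pm \frac{\kappa^2c}{p} \cdot \frac{p^2\beta(c)}{\kappa c} \, \omega_T = \pm \kappa\, p\, \beta(c)\, \omega_T.
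$$
By \eqref{eq-kappa} we also have $\alpha(c)=\beta(c)$ and $\prod_j \alpha(b_j)=-\kappa^3p\,\beta(c)$. Therefore
$$
\prod_{i<j}(z_i-z_j) = \pm v(a)\,v(b)\,\alpha(c)\,\beta(c)\prod_j\alpha(b_j) = \pm v(a)\,v(b)\,\kappa^3p\,\beta(c)^3.
$$
So $\Omega_X$ pulls back to $\pm\Omega_T$.
\end{proof}

\begin{proposition} \label{prop-contraction} \
\begin{enumerate}[a)]
\item The map $f$ is a birational contraction. Its exceptional divisors are exactly the components of $B_2$, and they have log discrepancy $\frac23$ over $Z$.
\item The group $\Bir(Y)$ acts by pseudo-automorphisms on $Z$ and on $(X,\Delta)$, and the maps $Y \to Z$ and $f$ are equivariant.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq-divOmega} and Proposition \ref{prop-birational}, the pairs $(X,\Delta)$ and $(Z,0)$ have the same log discrepancies $a(E)$. If $E$ is exceptional over $X$, its log discrepancy is at least two for $(X,0)$ and non-negative for $(X,B_2)$. Hence $a(E) \geq \frac43$. We conclude that
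\begin{equation} \label{eq-terminal}
E \text{ is a divisor on } X \iff a(E) \leq 1.
\end{equation}

a) Every prime divisor on $Z$ has $a(E)=1$, so by \eqref{eq-terminal} the map $f$ is a birational contraction. The components of $B_2$ have $a(E)=\frac23$, so they are contracted. The number of contracted divisors is $\rho(X)-\rho(Z)=21$, so there are no others.

b) Let $\gamma \in \Bir(Y)$. By \eqref{eq-N1}, the commutator of $\gamma$ and $\tau$ acts trivially on $N^1(Y)$. In particular it is biregular. It also acts trivially on the line $H^{2,0}(Y)$, hence on the transcendental lattice. An automorphism of $S^{[2]}$ that acts trivially on $H^2$ is the identity \cite[Prop.10]{Bea83}. So $\gamma$ commutes with $\tau$ and descends to a pseudo-automorphism of $Z$. This map multiplies $\Omega_Z$ by a constant, so it preserves log discrepancies. By \eqref{eq-terminal} it permutes the prime divisors of $X$, and it preserves $B_2$.
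\end{proof}

\begin{remark}
Since $B_2$ is contracted by $f$, it is the only member of $|-3K_X|$. Thus $\PsAut(X,\Delta)$ is the group of all pseudo-automorphisms of $X$.
\end{remark}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm-details}]
a) The section rings of divisors on $Z$ are the rings of $\tau$-invariants in the section rings of their pull-backs. So under \eqref{eq-N1}, a Mori dream cone on $Y$ is a Mori dream cone on $Z$. By Lemma \ref{lemma-HK}, the variety $Z$ is a Mori dream space up to $\Bir(Y)$. By Proposition \ref{prop-contraction} we can apply Theorem \ref{thm-lift}. Hence $X$ is a Mori dream space up to $\Bir(Y)$, and a fortiori up to $\PsAut(X,\Delta)$.

b) Let $e$ be the class of Lemma \ref{lemma-irrational}. The decomposition \eqref{eq-N1} is orthogonal for $q$, and $q$ restricts to the intersection form on $N^1(S)$. Moreover nef and effective classes on $S$ give nef and effective classes on $Y$. By (H1), the linear form
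$$
\ell: N^1(X) \to \R, \qquad D \mapsto q(e,f_*D)
$$
is non-negative on $\Psef(X)$. Since $f_*$ is surjective, $\ell$ is not proportional to a rational form.

The class $e$, the $18$ curves \eqref{eq-chains} and $\delta$ give $20$ linearly independent pseudoeffective classes on $Z$ that are orthogonal to $e$. Their pull-backs to $X$, together with the components of $B_2$, are $41$ linearly independent classes in $\Psef(X) \cap \ker \ell$. So this face has codimension one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cone}]
Conjecture \ref{conj-cone} follows from Theorem \ref{thm-details},a) and Proposition \ref{prop-formal},c).

Let $\Pi$ be the cone of Proposition \ref{prop-formal},b). An extremal ray of $\Eff(X)$ is contained in a translate of $\Pi$, so it is a translate of one of the finitely many extremal rays of $\Pi$. Similarly, the subring of the Cox ring with degrees in $\Pi \cap \Pic(X)$ is finitely generated, and the degree of every non-zero homogeneous element lies in a translate of $\Pi$. So there are finitely many effective divisors such that the equations of their translates generate the Cox ring.
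\end{proof}

By Proposition \ref{prop-formal},e) we also see that $\M{7}$ has only finitely many small $\Q$-factorial modifications up to isomorphism.

\begin{proof}[Proof of Theorem \ref{thm-fg}]
a) For $n=7$ this follows from Theorem \ref{thm-details},a) and Proposition \ref{prop-formal},a) and d). For $n<7$ we pull back by a forgetful morphism $\M{7} \to \M{n}$.

b) Let $\psi$ be the cotangent line bundle of the seventh marked point on $X=\M{7}$. It is the pull-back of $\sO_{\PP^4}(1)$ by a birational morphism $X \to \PP^4$ \cite{Kap93}. So $\psi$ is big and effective, and $H^1(X,\psi)=0$.

{\em Step 1. An irrational threshold.}
Let $\ell$ be as in the proof of Theorem \ref{thm-details}. Since $\psi$ is big, we may rescale $\ell$ so that $\ell(\psi)=1$. Consider the classes $D+t\psi$, where $t>0$ and $D$ is in the relative interior of $\Psef(X) \cap \ker \ell$. They form a non-empty open subset of $N^1(X)$. As $\ell$ is not rational, this subset contains a rational class $A$ such that $t_0:=\ell(A)$ is irrational. Passing to a multiple, we may assume that $A$ is integral. The class $A-t\psi$ is big for $t<t_0$, and it is not pseudoeffective for $t>t_0$.

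{\em Step 2. A ruled model.}
Let $\pi: \M{8} \to X$ be the universal curve, and let $\Theta \subset \M{8}$ be its seventh section. On every fibre of $\pi$, the line bundle $\sO(\Theta)$ is globally generated with $h^0=2$ and $h^1=0$. The exact sequence
$$
0 \to \sO_X \to \pi_*\sO(\Theta) \to \sO_X(-\psi) \to 0
$$
splits because $H^1(X,\psi)=0$. So $\Theta$ defines a birational morphism over $X$ from $\M{8}$ to the bundle of one-dimensional quotients
$$
P:=\PP(\sO_X \oplus \sO_X(-\psi)).
$$
Let $P_n$ be the fibre product of $n-7$ copies of $P$ over $X$. The forgetful maps that keep the first seven points and one more point define a birational morphism $\M{n} \to P_n$. It therefore suffices to find our line bundle on $P_n$.

{\em Step 3. Conclusion.}
Fix an integer $k>t_0$. Let $L$ be the sum of the pull-back of $A$ and of $k$ times each of the $n-7$ tautological classes. Then
$$
R(P_n;L) = \bigoplus_{m \in \N} \ \bigoplus_{j \in \{0,\ldots,mk\}^{n-7}} H^0(X, mA-|j|\psi),
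$$
where $|j|$ is the sum of the entries of $j$. The summands with $|j| \leq mt_0/2$ show that $L$ is big. The ring is graded by $(m,|j|)$, and by Step 1 the supremum of $|j|/m$ over the non-zero graded pieces with $m>0$ is $t_0$. If the ring were finitely generated, this supremum would be attained by a homogeneous generator. This is impossible since $t_0$ is irrational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-quotient}]
We regard $N^1(Z)$ as a subspace of $N^1(Y)$. By Lemma \ref{lemma-HK} and Proposition \ref{prop-formal},a), every rational polyhedral cone in $\Psef(Z)$ is a Mori dream cone on $Y$. Taking invariants, we see that it is a Mori dream cone on $Z$.

Gachet proved the movable cone conjecture for $(Z,\Delta_Z)$ \cite{Gac25}. In particular there is a rational polyhedral cone $\Sigma \subset \cMov(Z)$ whose translates under $\PsAut(Z,\Delta_Z)$ contain all the rational big movable classes. For a face $\sigma$ of $\Sigma$ containing a class with $q>0$, let $\Pi_\sigma$ be the cone generated by $\sigma$ and the prime divisors on $Z$ orthogonal to $\sigma$. As in the proof of Lemma \ref{lemma-HK}, there are only finitely many such divisors. So $\Pi_\sigma$ is a Mori dream cone.

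Let $D$ be a big $\Q$-divisor on $Z$, and write $D=P+N$ with $N$ its asymptotic fixed part. This decomposition is compatible with pseudo-automorphisms, and it pulls back to the decomposition of (H1). After a translation, $P$ lies in the relative interior of some $\sigma$, and then $D \in \Pi_\sigma$ as before. Thus $Z$ is a Mori dream space up to $\PsAut(Z,\Delta_Z)$, and hence up to every subgroup of finite index.

There are only finitely many divisors over $(Z,\Delta_Z)$ with log discrepancy less than one \cite[Prop.2.36]{KM98}. The subgroup fixing each of them has finite index, and it acts on $(X,\Delta)$ by pseudo-automorphisms. By Theorem \ref{thm-lift}, the variety $X$ is a Mori dream space up to this subgroup, and hence up to $\PsAut(X,\Delta)$. We conclude by Proposition \ref{prop-formal},c).
\end{proof}

\end{document}
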